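\documentclass{amsart}
\usepackage[margin=95pt]{geometry}
\usepackage{amssymb,amsmath,enumitem}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rad}{rad}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\bx}{{\mathbf x}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\begin{document}

\title[Pillai's equation for almost all exponents]
{Gaps between perfect powers : almost all prime exponents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for almost all pairs of primes $p<q$ ordered by their product, every $q$-th power exceeding $1$ lies at distance more than $q^{1-\varepsilon}$ from every other $p$-th power. In particular, for each $k\neq0$, Pillai's equation $x^p-y^q=k$ is insoluble for almost all such pairs. We prove a similar result for the greatest prime factor of $x^p-y^q$. The proofs rest on a bound for the extent to which several algebraic numbers, all very close to $1$, can simultaneously be powers modulo a given group.
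\end{abstract}
\maketitle

%------------------------------
\section{Introduction}
%------------------------------

Pillai conjectured that the gaps between consecutive perfect powers tend to infinity (see \cite{Wal2} for the history). Equivalently, for each nonzero integer $k$, the equation
\begin{equation}\label{Pillai}
x^p-y^q=k,\qquad |x|,|y|\geq 2,
\end{equation}
should have finitely many solutions in integers $x,y$ and primes $p,q$. The case $p=q$ is elementary, so we may suppose that $p<q$. By Siegel's theorem, each pair $(p,q)$ contributes finitely many solutions. The conjecture therefore asserts that \eqref{Pillai} is insoluble for all but finitely many pairs of primes. This is known only for $k=\pm1$, through the work of Tijdeman \cite{Tij} and Mih\u{a}ilescu \cite{Mih}.

For general $k$, the basic result is the theorem of Schinzel and Tijdeman \cite{ST}, which bounds one exponent in terms of the other. The following explicit form is a special case of \cite[Theorem 2.3]{BEG}.

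\begin{thm}[Schinzel and Tijdeman; B\'erczes, Evertse and Gy\H{o}ry]\label{thm:ST}
If equation \eqref{Pillai} has a solution, then
$$
q\leq (10p^2)^{40p}\,|k|^{11p}.
$$
\end{thm}

When $p=2$, we have the Lebesgue--Nagell equation, and bounds of this type can be made the basis of a complete solution. Bennett and Siksek \cite{BS} find all coprime solutions with $p=2$ for which $k$ is negative and has no prime factor above $11$, and Lombardo \cite{Lom} has recently settled $k=2,3,5$. There is also recent work of Pasten \cite{Pas} on squares and cubes, and of Bugeaud \cite{Bug2} on the case where one base is composed of given primes. In each of these, an exponent, or the set of primes dividing a base, is held fixed.

Much less is known when both exponents grow. The bound in Theorem \ref{thm:ST} is exponential in $p$ because it involves the class number and regulator of $\Q(k^{1/p})$. It says nothing unless $p<\log q$, and such pairs are rare. Indeed, let us order the pairs by the product $pq$, which is roughly twice the genus of the curve \eqref{Pillai}. By a theorem of Landau,
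\begin{equation}\label{Landau}
\#\{(p,q)\;:\;p<q,\ pq\leq T\}\sim \frac{T\log\log T}{\log T},
\end{equation}
and the proportion of these with $p<\log q$ tends to $0$. As far as we are aware, it has not been shown even that $x^p-y^q=2$ is insoluble for a positive proportion of the pairs.

Our main result is that the proportion is $100\%$, for every $k$. It also allows $k$ to grow with the exponents.

\begin{thm}\label{thm:main}
Let $0<\varepsilon<1$. Call a pair of primes $(p,q)$ exceptional if there are integers $x,y$ with $|y|\geq2$ and
$$
0<|x^p-y^q|\leq q^{1-\varepsilon}.
$$
\begin{enumerate}[label=(\roman*)]
\item There is an effectively computable $C(\varepsilon)$ such that, for every prime $p$ and every $Q\geq p^{C(\varepsilon)}$, the pair $(p,q)$ is exceptional for at most $Q^{1-\varepsilon/2}$ primes $q\leq Q$.
\item Only $O_\varepsilon(T/\log T)$ of the pairs counted in \eqref{Landau} are exceptional.
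\end{enumerate}
\end{thm}

One may also restrict the prime factors of the gap rather than its size, as is done in \cite{BS}. Write $P(m)$ for the greatest prime factor of $m$, with $P(\pm1)=1$.

\begin{thm}\label{thm:gpf}
There is an effectively computable absolute constant $C$ with the following property. If $p$ is prime and $Q=p^\tau$ with $\tau\geq C$, then, for all but at most $Q^{1/2}$ primes $q\leq Q$, we have
$$
P(x^p-y^q)>\tfrac14\,\tau\log\tau
$$
for all coprime integers $x\geq1$ and $y\geq2$. Consequently, for fixed $B$, only $O_B(T/\log T)$ of the pairs counted in \eqref{Landau} admit such $x,y$ with $P(x^p-y^q)\leq B$.
\end{thm}

Thus, for a fixed base $z$ and almost all pairs $(p,q)$, the Fermat--Catalan equation $x^p\pm z^r=y^q$ has no such solution for any $r$. For $p=2$, Theorem \ref{thm:gpf} gives a lower bound of order $\log q\log\log q$ for almost all $q$. Bugeaud's bound \cite{Bug}, which is valid for every $q$, has order $\log q$.

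Both theorems come from counting solutions. Although we cannot exclude the exponents between a power of $p$ and the exponential bound of Theorem \ref{thm:ST}, we show that this entire range contains only polynomially many solutions.

\begin{thm}\label{thm:count}
There is an effectively computable absolute constant $C$ with the following property. Let $p$ be prime, and let $S$ be a set of $s\geq1$ primes, none exceeding $B$. Then there are at most
$$
(ps)^{Cs}\log B
$$
pairs $(x^p,y^n)$, with $x\geq1$ and $y\geq2$ coprime and $n\geq(pB)^C$, for which every prime factor of $x^p-y^n$ lies in $S$.
\end{thm}

These results are unconditional; in particular, we make no use of the $abc$ conjecture. They do not prove Pillai's conjecture, and they say nothing when $p$ and $q$ are of comparable size.

As in \cite{ST}, we factor $x^p-k$ and attach to each solution an algebraic number which is very close to $1$ and is, up to units and the class group, a $q$-th power. We then treat many solutions, with different exponents, at once. They share the same units and class group, so the exponential cost of these is paid only once. There are two ingredients :
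\begin{itemize}
\item an index bound (Theorem \ref{thm:index}) for groups generated by numbers close to $1$, which loses only a polynomial factor for each generator and is independent of the heights of these numbers;
\item a packing argument, which converts a bound of order $p$ for the multiplicative rank of the solutions into a bound $p^{O(1)}$ for their number.
\end{itemize}
The idea of applying simultaneous linear forms in logarithms to perfect powers is due to Loxton \cite{Lox}, who studied powers in a short interval. His estimates and those of Gaudron \cite{Gau} lose, for each form, a factor at least exponential in the number of logarithms. This is too much for our purposes, so we prove what we need directly.

The paper is organized as follows. Section \ref{sec:index} contains the index bound. In Section \ref{sec:large}, we apply it to the equation $x^p-kz^p=\pm y^n$ with $n$ large. In Section \ref{sec:proofs}, we deduce Theorems \ref{thm:main}, \ref{thm:gpf} and \ref{thm:count}.

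%------------------------------
\section{Numbers close to $1$ : an index bound}\label{sec:index}
%------------------------------

Let $L$ be a number field of degree $D$ and let $v$ be a place of $L$. We normalize $|\cdot|_v$ to extend the usual or an $\ell$-adic absolute value on $\Q$. If $v$ is finite, then $L_v$ is the completion, $\ell_v$ is the residue characteristic and $\mathrm N(v)$ is the size of the residue field. If $v$ is infinite, we put $L_v=\C$ and $\ell_v=\mathrm N(v)=2$.

We write $h$ for the absolute logarithmic height. It induces a seminorm on $L^*\otimes\mathbb R$, and we have Liouville's inequality
\begin{equation}\label{Liouville}
\bigl|\log|\beta|_v\bigr|\leq Dh(\beta)\qquad(\beta\in L^*).
\end{equation}
Throughout, $c_1,c_2,\ldots$ are effectively computable positive absolute constants. The purpose of this section is to prove the following.

\begin{thm}\label{thm:index}
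Let $\kappa\geq1$, $t\geq1$, $r\geq0$ and $m=t+r$. Let $u_1,\ldots,u_t,\eta_1,\ldots,\eta_r\in L^*$ be multiplicatively independent, with $|\eta_j|_v=1$ for all $j$ if $v$ is finite, and suppose that
$$
\log|u_i-1|_v\leq-h(u_i)/\kappa\qquad(1\leq i\leq t).
$$
Let $\Gamma$ be a subgroup of $L^*$ containing these $m$ numbers, and suppose that, modulo roots of unity, they generate a subgroup of finite index $I$ in $\Gamma$. Then
$$
I\leq(\mathrm N(v)\,\Omega)^2\,(\ell_v\,mD\kappa)^{c_1m},\qquad\text{where}\quad\Omega=\prod_{j=1}^r\max\{1,h(\eta_j)\}.
$$
\end{thm}

Geometry of numbers, as in \cite{LvdP}, bounds such an index in terms of the heights of all $m$ generators. Here the heights of the $u_i$ do not appear. We use Schneider's method in several variables, with Fel'dman's binomial polynomials and an auxiliary function obtained from the box principle; see \cite{Wal}. Working on an extremal subspace is a device of Philippon and Waldschmidt \cite{PW}.

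\subsection{The zero estimate}
We need the following case, without multiplicities, of \cite[Th\'eor\`eme 2.1]{Phi}. The constants attached there to the factors of the group equal $1$, since translations preserve the degree in each variable.

\begin{thm}[Philippon]\label{thm:zero}
Let $\Sigma$ be a finite subset of the group $\mathbb G=\C^w\times\C^*$ containing the identity, and let $T_0,\ldots,T_w$ be positive integers. Suppose that a nonzero polynomial, of degree at most $T_j$ in $X_j$ $(1\leq j\leq w)$ and at most $T_0$ in $Y$, vanishes at every product of $w+1$ elements of $\Sigma$. Then there is a subgroup $\mathbb G'\neq\mathbb G$, of the form $W'\times\{1\}$ or $W'\times\C^*$ with $W'$ a subspace of $\C^w$, such that
$$
\#(\Sigma\,\mathbb G'/\mathbb G')\cdot\deg\mathbb G'\leq(w+1)!\,T_0T_1\cdots T_w.
$$
\end{thm}

Here $\deg\mathbb G'$ is the degree of the closure of $\mathbb G'$ in $(\mathbb P^1)^{w+1}$ with respect to $\mathcal O(T_1,\ldots,T_w,T_0)$. If the $X_j$ with $j\in J'$ form a system of coordinates on $W'$, it is at least
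\begin{equation}\label{degrees}
\prod_{j\in J'}T_j\qquad\text{or}\qquad(\dim W'+1)!\;T_0\prod_{j\in J'}T_j,
\end{equation}
in the two cases respectively.

\subsection{Lattices of logarithms}

\begin{prop}\label{prop:lattice}
Let $m,d\geq1$ and $0\leq t\leq m$ be integers, and let $\Lambda\subseteq d^{-1}\Z^m$ be a lattice of rank $m$. Let $\theta_1,\ldots,\theta_m\in L_v$ be linearly independent over $\Q$, and put $\theta(\bx)=\sum x_i\theta_i$. Let $A_1,\ldots,A_m$ and $G$ be positive integers with
$$
G\geq10^3m^2D\log(3\ell_vd).
$$
Suppose that
\begin{enumerate}[label=(\roman*)]
\item if $v$ is finite, then $|\theta(\bx)|_v\leq\ell_v^{-2}$ for all $\bx\in\Lambda$; if $v$ is infinite, then $|\theta_i|\leq A_i$ for all $i$, $t<m$ and $\theta_m=2\pi\sqrt{-1}$;
\item for $\bx\in\Lambda$, the number $\gamma(\bx)=\exp\theta(\bx)$ lies in $L$ and has height at most $\sum|x_i|A_i$;
\item for $i\leq t$, we have $A_i\geq G^2$ and $|\theta_i|_v\leq e^{-A_i/G}$.
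\end{enumerate}
Then
$$
(\det\Lambda)^{-1}\leq G^{13m}\prod_{i>t}A_i.
$$
\end{prop}

\begin{proof}
Let $\Delta$ be a large multiple of $GA_1\cdots A_m$; eventually it will tend to infinity. Put
$$
\lambda=\Delta/G,\qquad\lambda_i=G\Delta/A_i\quad(i\leq t),\qquad\lambda_i=\lambda\quad(i>t).
$$
By (iii), we may order the first $t$ indices so that $\lambda_1\leq\cdots\leq\lambda_m\leq\lambda$.

For a subspace $W$ of $\Q^m$ or $\C^m$, let $J(W)$ be the set of $j$ for which $x_j$ is not, on $W$, a linear combination of $x_{j+1},\ldots,x_m$. The $x_j$ with $j\in J(W)$ are coordinates on $W$, and $W'\subseteq W$ implies $J(W')\subseteq J(W)$. Define
$$
\cH(W)=(\dim W+1)!\prod_{j\in J(W)}m^2\lambda_j
\qquad\text{and}\qquad
\cB=\Bigl\{\bx\in\Lambda\;:\;|x_i|\leq\frac{\Delta}{G^7A_i}\text{ for all }i\Bigr\}.
$$
For $W\subseteq\Q^m$, let $\nu(W)$ be the largest number of points of $\cB$ in a coset of $W$. Among the subspaces of $\Q^m$ which maximize $\nu(W)/\cH(W)$, choose one, $W$, of least dimension $w$. We will show that
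\begin{equation}\label{claim}
\nu(W)\leq G^3\,\cH(W).
\end{equation}
Granting this, maximality gives $\#\cB\leq G^3\cH(\Q^m)$. As $\Delta\to\infty$, we have $\#\cB\sim(\det\Lambda)^{-1}\prod_i 2\Delta/(G^7A_i)$, and so
$$
(\det\Lambda)^{-1}\leq G^3(m+1)!\,m^{2m}G^{8m}\prod_{i>t}A_i\leq G^{13m}\prod_{i>t}A_i,
$$
as required.

Inequality \eqref{claim} is trivial if $w=0$, so let $w\geq1$ and write $J=J(W)$. Although $W$ depends on $\Delta$, there are only finitely many possibilities for $J$, and all the estimates below are uniform in $W$. Translating the points of $\cB$ in a fullest coset of $W$, we obtain a set $\Sigma\subset\Lambda\cap W$ of $\nu(W)$ points, containing $0$. Let $\Sigma'$ be the set of sums of $w+1$ elements of $\Sigma$. Since $2(m+1)\leq G$, every $\bx\in\Sigma'$ satisfies
\begin{equation}\label{size}
|x_i|\leq\frac{\Delta}{G^6A_i}\qquad\text{and}\qquad G^3\sum_i|x_i|A_i\leq\frac{\Delta}{G^2}.
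\end{equation}

Let $V(T)$ be the $L_v$-span of the monomials $\prod_{j\in J}x_j^{a_j}$ with $\sum a_j/\lambda_j\leq T$. Then $V(T)V(T')\subseteq V(T+T')$. On $W$, a linear form in $x_i,\ldots,x_m$ is a combination of the $x_j$ with $j\in J$ and $j\geq i$. Hence any polynomial of degree at most $\lambda_i$ in such a form belongs to $V(1)$. Moreover, $\dim V(T)\sim T^w\prod_{j\in J}\lambda_j/w!$ as $\Delta\to\infty$, whence
\begin{equation}\label{doubling}
\dim V(m^2+m)\leq3\dim V(m^2).
\end{equation}

\medskip\noindent\emph{Step 1 : approximating $\gamma^s$ by polynomials.}
Write $\psi(\bx)=\sum_{i>t}x_i\theta_i$. For an integer $s$ with $0\leq s<G^3$, consider the factorization
$$
\gamma(\bx)^s=e^{s\psi(\bx)}\prod_{i\leq t}e^{sx_i\theta_i}.
$$
Replace the first factor (which is $1$ if $t=m$) by the first $\Delta$ terms of its exponential series, and the factor of index $i$ by the first $\lambda_i$ terms of its series. Since $\Delta=G\lambda$, the result is a function
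$$
\Pi_s\in\sum_{b=0}^{G-1}\psi^{b\lambda}\,V(m).
$$
We claim that
\begin{equation}\label{approx}
|\gamma(\bx)^s-\Pi_s(\bx)|_v\leq e^{-\Delta/4}\qquad(\bx\in\Sigma').
\end{equation}

Suppose that $v$ is infinite. If $|\omega|\leq a/2$, the first $a$ terms of the series for $e^\omega$ leave an error of at most $2(e|\omega|/a)^a$. By \eqref{size}, we have $|s\psi|\leq\Delta/G^2$ and $|sx_i\theta_i|\leq\lambda_iG^{-4}e^{-A_i/G}$. As $\lambda_iA_i/G=\Delta$ for $i\leq t$, each factor changes by at most $2e^{-\Delta}$. The moduli of the exponents sum to at most $\Delta/G^2$, so the product changes by at most $2me^{-\Delta+\Delta/G^2}$. This gives \eqref{approx}.

Suppose that $v$ is finite. Then $|x_i|_v\leq d\leq e^{G/2}$, so that $|sx_i\theta_i|_v\leq e^{-A_i/(2G)}\leq\ell_v^{-2}$ for $i\leq t$. By (i), we also have $|s\psi|_v\leq\ell_v^{-2}$. In particular, all the series converge. For $|\omega|_v\leq\ell_v^{-2}$ we have $|\omega^a/a!|_v\leq|\omega|_v^{a/2}$. Each factor is therefore a unit and changes by at most $e^{-\Delta/4}$, which again gives \eqref{approx}.

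\medskip\noindent\emph{Step 2 : the auxiliary function.}
Put $\delta=1/(100D)$, and consider the $M=G^3\dim V(m^2)$ linearly independent polynomials
\begin{equation}\label{basis}
Y^s\prod_{j\in J}\binom{dX_j}{a_j},\qquad0\leq s<G^3,\quad\sum_{j\in J}a_j/\lambda_j\leq m^2.
\end{equation}
Note that $M$ is bounded by a polynomial in $\Delta$. On $\Sigma'$, each $dx_j$ is an integer of modulus at most $d\lambda$. Since $\sum a_j\leq m^2\lambda$, the product of binomial coefficients in \eqref{basis} is an integer of modulus at most
$$
\prod_{j\in J}\binom{d\lambda+a_j}{a_j}\leq\binom{(d+1)m^2\lambda}{m^2\lambda}\leq(6d)^{m^2\lambda}\leq e^{\delta\Delta}.
$$

There are more than $e^{\delta\Delta M}$ linear combinations of the polynomials \eqref{basis} with integer coefficients in $[0,e^{\delta\Delta}]$. In each, replace $X_j$ by $x_j$ and $Y^s$ by $\Pi_s$. The results lie in the space $\cE$ of functions on $\Sigma'$ obtained by restricting $\sum_{b<G}\psi^{b\lambda}V(m^2+m)$. By \eqref{doubling},
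$$
\dim\cE\leq3M/G^2.
$$
Give $\cE$ the supremum norm. If $v$ is infinite, our functions have norm at most $2Me^{3\delta\Delta}\leq e^{\Delta/4}$. Comparing volumes, we can cover them by $(3e^{\Delta/2})^{2\dim\cE}$ balls of radius $e^{-\Delta/4}$. If $v$ is finite, they lie in the unit ball. This is a free module of rank $\dim\cE$ over the valuation ring, so $(\ell_ve^{\Delta/4})^{D\dim\cE}$ such balls suffice. In both cases the number of balls is at most
$$
e^{2D\Delta\dim\cE}\leq e^{6D\Delta M/G^2}<e^{\delta\Delta M}.
$$

Two of the combinations therefore fall in the same ball. Let $F(X,Y)\neq0$ be their difference. By \eqref{approx},
$$
|F(\bx,\gamma(\bx))|_v\leq(2+Me^{2\delta\Delta})e^{-\Delta/4}\leq e^{-\Delta/5}\qquad(\bx\in\Sigma').
$$
On the other hand, $F(\bx,Y)$ is an integer polynomial of degree less than $G^3$ and length at most $Me^{2\delta\Delta}$. By (ii) and \eqref{size}, the height of $F(\bx,\gamma(\bx))$ is at most $4\delta\Delta=\Delta/(25D)$. It follows from \eqref{Liouville} that $F(\bx,\gamma(\bx))=0$ for all $\bx\in\Sigma'$.

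\medskip\noindent\emph{Step 3 : applying the zero estimate.}
Embed $L$ in $\C$. We apply Theorem \ref{thm:zero} to the points $(\bx,\gamma(\bx))$, $\bx\in\Sigma$, of $(W\otimes\C)\times\C^*$, with degrees $m^2\lambda_j$ $(j\in J)$ and $T_0=G^3$. The right-hand side of its conclusion is $G^3\cH(W)$.

Suppose that $\mathbb G'=W'\times\C^*$, and put $W''=W'\cap\Q^m$. Then $\dim W''<w$. Our points meet at least $\nu(W)/\nu(W'')$ cosets of $\mathbb G'$, and \eqref{degrees} gives $\deg\mathbb G'\geq G^3\cH(W')\geq G^3\cH(W'')$. Hence $\nu(W'')/\cH(W'')\geq\nu(W)/\cH(W)$, contrary to the choice of $W$.

Thus $\mathbb G'=W'\times\{1\}$. If our points lie in distinct cosets, then \eqref{claim} follows at once. Two points in the same coset differ by a nonzero $\bx\in W'\cap\Lambda$ with $\gamma(\bx)=1$. Since the $\theta_i$ are linearly independent, this can happen only if $v$ is infinite and $\bx\in\Z\cdot(0,\ldots,0,1)$. In that case $m\in J(W')$, so that $\deg\mathbb G'\geq\lambda$, while each coset contains at most $2\Delta/G^7+1\leq\lambda$ of our points. We again obtain \eqref{claim}.
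\end{proof}

\subsection{Proof of Theorem \ref{thm:index}}
Denote the $m$ given numbers by $\beta_1,\ldots,\beta_m$. They form a basis of $\Gamma\otimes\Q$, and the coordinate vectors of the elements of $\Gamma$ form a lattice containing $\Z^m$ with index $I$.

If $v$ is infinite, let $\theta_i$ be the principal logarithm of $\beta_i$, let $\theta_{m+1}=2\pi\sqrt{-1}$, and put
$$
\Lambda=\{\bx\in\Q^{m+1}\;:\;\exp\theta(\bx)\in\Gamma\}.
$$
This contains $\Z^{m+1}$ with index $d=I\cdot\#\Gamma_{\rm tors}$. In this case we put $f=1$.

If $v$ is finite, write $\ell=\ell_v$ and normalize the valuation so that $\ell$ has valuation $1$. If $\beta-1$ has valuation $b>0$, then $b\geq1/D$, and $\beta^\ell-1$ has valuation at least $\min\{\ell b,b+1\}$. There is thus a power $f\leq D\ell^2$ of $\ell$ such that $|\beta-1|_v<1$ implies $|\beta^f-1|_v\leq\ell^{-2}$. All elements of $\Gamma$ are units at $v$, and the kernel of the $\ell$-adic logarithm on the units consists of the roots of unity. Put $\theta_i=f\log\beta_i$ and $d=I$. Let $\Lambda$ consist of the coordinate vectors $\bx$ of those $\beta\in\Gamma$ with $|\beta-1|_v<1$. For such $\beta$, we have $|\theta(\bx)|_v\leq\ell^{-2}$ and $\exp\theta(\bx)=\beta^f$.

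In both cases, the $\theta_i$ are linearly independent over $\Q$, the vectors of $d\Lambda$ are integral, and
$$
I\leq d\leq\mathrm N(v)/\det\Lambda.
$$
Put $G=\lceil10^3(m+1)^2D^2\ell_v^2\kappa\log(3\ell_vd)\rceil$. Call $\beta_i$ \emph{large} if it is one of $u_1,\ldots,u_t$ and has height at least $G^2$. For large $\beta_i$, take $A_i=\lceil fh(\beta_i)\rceil$, so that
$$
|\theta_i|_v\leq2|\beta_i-1|_v\leq2e^{-h(\beta_i)/\kappa}\leq e^{-A_i/G}.
$$
For the other $\beta_i$, take $A_i=G\lceil h(\beta_i)\rceil$, which exceeds both $fh(\beta_i)$ and $Dh(\beta_i)+\pi$. If $v$ is infinite, take also $A_{m+1}=G$. With the large $\beta_i$ listed first, the hypotheses of Proposition \ref{prop:lattice} hold, and the product of the remaining $A_i$ is at most $G^{3(m+1)}\Omega$. Therefore
$$
d\leq\mathrm N(v)\,\Omega\,G^{16(m+1)}\leq\mathrm N(v)\,\Omega\,G^{32m}.
$$
Since $(\log(3\ell_vd))^{32m}\leq(64m)^{32m}(3\ell_vd)^{1/2}$, the theorem follows on dividing by $d^{1/2}$ and squaring. \qed

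%------------------------------
\section{The equation $x^p-kz^p=\pm y^n$ : large exponents}\label{sec:large}
%------------------------------

In this section, we fix a prime $p$, a nonzero integer $k$, a place $v$ of $\Q$ and a real number $\kappa\geq1$. Let $g-1$ be the number of primes whose $p$-th power divides $k$, and let $\rad(k)$ be the product of the primes dividing $k$. Choose real numbers $R$ and $N$ with
\begin{equation}\label{RN}
R\geq\max\{3,\;p\rad(k),\;|k|^{1/p}\}\qquad\text{and}\qquad N\geq Z^{c_2},\quad\text{where }Z=p\kappa\ell_v\log R.
\end{equation}
Here $c_2$ is a sufficiently large constant. Put
$$
\sigma=g+\frac{\log R}{\log N},
$$
and note that $Z\geq4$ and $1\leq\sigma\leq4\log R$. By a \emph{solution} we will mean a quadruple of integers $(x,y,z,n)$ with
\begin{equation}\label{eq-main}
x^p-kz^p=\pm y^n,\quad\gcd(x,z)=1,\quad z\geq1,\quad y\geq2,\quad n\geq N,\quad\log|x/z|_v\geq h(x/z)/\kappa.
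\end{equation}
We shall prove the following.

\begin{prop}\label{prop:count}
The ratio $x/z$ takes at most $(p\kappa)^{c_3\sigma}\log\ell_v$ values on the solutions of \eqref{eq-main}. Moreover, every solution has $n\leq N^{c_3p\sigma}$.
\end{prop}

Implied constants in this section are absolute, effective and independent of the choice of $c_2$.

\subsection{Factoring the equation}
Let $\alpha_1$ be a root of $X^p-k$, chosen to be rational if possible. Let $\zeta$ be a primitive $p$-th root of unity, and put
$$
\alpha_2=\zeta\alpha_1,\qquad K_1=\Q(\alpha_1),\qquad K_2=\Q(\alpha_2),\qquad L=\Q(\alpha_1,\zeta).
$$
Extend $v$ to $L$. The Galois group of $L$ embeds in the affine group of $\Z/p\Z$, whose elements have order at most $p$. Hence $D\leq p^2$ and $\mathrm N(v)\leq\ell_v^{\,p}$.

Let $S_0$ consist of $p$ and the primes $\ell$ with $\ell^p\mid k$, omitting $\ell_v$ if $v$ is finite. Let $h_0$ be the product of the class numbers of $K_1$ and $K_2$.

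\begin{lem}\label{lem:units}
The subspace of $L^*\otimes\Q$ spanned by the $S_0$-units of $K_1$ and $K_2$ has a basis of $S_0$-units $\eta_1,\ldots,\eta_r$ with $r\leq4p\sigma$ and
$$
\log(h_0\Omega)\ll p\sigma\log N,\qquad\text{where}\quad\Omega=\prod_{j}\max\{1,h(\eta_j)\}.
$$
\end{lem}

\begin{proof}
Let $K$ be $K_1$ or $K_2$. It has degree at most $p$, is unramified outside $pk$, and is tamely ramified away from $p$. A prime above $p$ with ramification index $e\leq p$ occurs in the different with exponent less than $2e$. The discriminant of $K$ thus has modulus at most $R^{2p}$.

Write $h_K$, $R_K$ and $R_{S_0}$ for the class number, regulator and $S_0$-regulator. There are at most $pg$ primes above $S_0$, each of norm at most $R^p$. The standard estimates collected in \cite[Section 3.3]{BEG} therefore give
$$
R_K\geq0.2,\qquad h_KR_K\leq R^p(2p\log R)^p,\qquad R_{S_0}\leq h_KR_K(p\log R)^{pg}.
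$$
The group of $S_0$-units of $K$ has rank $a\leq2pg$. If $a\geq1$, then by \cite[Lemma 1]{BG} it has a fundamental system whose heights have product at most $(a!)^2R_{S_0}$. Each of these heights is $\gg p^{-2}$, by Voutier's form of Dobrowolski's theorem (see \cite[Section 3.4]{BEG}). Choosing a basis from the union of the two systems, we find that
$$
\log(h_0\Omega)\ll p\log R+pg\log(p\log R)\ll p\sigma\log N.
$$
The lemma follows.
\end{proof}

To each solution we attach the number
$$
u=\frac{x-\alpha_1z}{x-\alpha_2z}\in L^*.
$$
It determines $x/z$. Let $\cU$ be the set of these numbers.

\begin{lem}\label{lem:close}
For every solution, we have $h(u)\geq n/(4p)$ and $\log|u-1|_v\leq-h(u)/(4\kappa)$.
\end{lem}

\begin{proof}
Put $H=h(x/z)$. From $2^n\leq2R^pe^{pH}$ and \eqref{RN}, we obtain $H\geq n/(2p)\geq2\kappa\log4R$. With $\omega=x/(\alpha_1z)$, we have $u=(\omega-1)/(\omega-\zeta)$ and $\omega=(\zeta u-1)/(u-1)$. Hence $|h(u)-H|\leq\log2R$, and so $H/2\leq h(u)\leq2H$. Finally,
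$$
|u-1|_v=\frac{|\alpha_1-\alpha_2|_v}{|x/z-\alpha_2|_v}\leq4Re^{-H/\kappa}\leq e^{-H/(2\kappa)},
$$
which gives the second assertion.
\end{proof}

Theorem \ref{thm:index}, with $4\kappa$ in place of $\kappa$, thus applies to any multiplicatively independent family consisting of at least one member of $\cU$ and some of the $\eta_j$. If the family has $m$ members, then any index $I$ as in that theorem satisfies
\begin{equation}\label{index}
I\leq(\ell_v^{\,p}\,\Omega)^2(4\kappa\ell_vp^2m)^{c_1m}.
\end{equation}
We may omit $\Omega$ here if none of the $\eta_j$ is used.

\begin{lem}\label{lem:rank}
The set $\cU\cup\{\eta_1,\ldots,\eta_r\}$ spans a subspace of $L^*\otimes\Q$ of dimension $\ll p\sigma$. If a solution has $u$ independent of the $\eta_j$, then $\log n\ll p\sigma\log N$.
\end{lem}

\begin{proof}
Consider a solution and a prime $\ell\notin S_0$ dividing $y$. Then $\ell\nmid z$. If $v$ is finite, then $\ell_v\mid z$, so that $\ell\neq\ell_v$. It follows that $\ell\neq p$ and $\ell^p\nmid k$. If $\ell$ divided $k$, it would divide $x$, and we would have $\ord_\ell(y^n)=\ord_\ell(k)<p<n$, which is absurd. So $\ell\nmid pkz$, and each prime of $L$ above $\ell$ divides just one of the $p$ factors $x-\zeta^a\alpha_1z$ of $\pm y^n$. Therefore, for $j=1,2$, the ideal of $K_j$ generated by $x-\alpha_jz$ is an $n$-th power apart from primes above $S_0$.

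Now take $t\geq1$ solutions $(x_i,y_i,z_i,n_i)$ for which $u_1,\ldots,u_t,\eta_1,\ldots,\eta_r$ are independent. Let $\mathfrak a_{ij}^{n_i}$ be the part of $(x_i-\alpha_jz_i)$ prime to $S_0$. The vectors $(b_i)\in\Z^t$ for which $\prod_i\mathfrak a_{ij}^{b_i}$ is a principal ideal $(\beta_j)$ of $K_j$, for both $j$, form a lattice of index at most $h_0$. For such a vector, and with $n_0=n_1\cdots n_t$, the number
$$
\beta_j^{n_0}\prod_i(x_i-\alpha_jz_i)^{-b_in_0/n_i}
$$
is an $S_0$-unit of $K_j$. Thus $\beta_1/\beta_2$ lies in the span of $u_1,\ldots,u_t,\eta_1,\ldots,\eta_r$, and its $u_i$-coordinate is $b_i/n_i$. Adjoin these quotients, for a basis of the lattice, to the group generated by $u_1,\ldots,u_t,\eta_1,\ldots,\eta_r$. Projecting to the first $t$ coordinates, we see that the resulting index $I$ is at least $n_1\cdots n_t/h_0$. By \eqref{index} and Lemma \ref{lem:units},
\begin{equation}\label{product}
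N^t\leq n_1\cdots n_t\leq N^{c_4p\sigma}\bigl((t+r)Z^3\bigr)^{c_1(t+r)},
\end{equation}
where $c_4$ does not depend on $c_2$.

Put $\rho=(2c_4+9)p\sigma$. Since $\rho\ll Z$, we may take $c_2$ so large that
\begin{equation}\label{rho}
(\rho Z^3)^{c_1}\leq N^{1/2}.
\end{equation}
If $t+r\leq\rho$, then \eqref{product} yields $t\leq2c_4p\sigma+r$, and so
$$
t+r\leq(2c_4+8)p\sigma\leq\rho-2.
$$
We also have $r\leq\rho-2$. Adding independent members of $\cU$ to the $\eta_j$ one at a time, we can therefore never pass $\rho-2$. This proves the first assertion. The second is the case $t=1$ of \eqref{product}.
\end{proof}

\subsection{The heights of the solutions}
We keep the number $\rho\ll p\sigma$ from the last proof.

\begin{lem}\label{lem:scales}
The heights of the members of $\cU$ lie in $O\bigl((p\sigma)^2\log(p\sigma\kappa\ell_v)\bigr)$ intervals of the form $[U,2U]$. Every solution has $\log n\ll p\sigma\log N$.
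\end{lem}

\begin{proof}
We write $L^*\otimes\Q$ additively. Suppose that $u\in\cU$ and $u=\sum b_iw_i$, where the $b_i$ are rational and the $w_i$ are independent members of $\cU\cup\{\eta_1,\ldots,\eta_r\}$. If $b_j\neq0$, we may exchange $w_j$ for $u$ to obtain another independent family. Let $I$ be its index, modulo roots of unity, in the group generated by $u$ and all the $w_i$. The $u$-coordinate of $Iw_j$ in the new family is $I/b_j$, which must be a nonzero integer. Hence $|b_j|\leq I$, and $I$ is bounded by \eqref{index}.

List $\cU$ in order of increasing height, and select each member that is independent of its predecessors. At most $\rho$ members $w_i$ are selected. Every $u\in\cU$ is a combination of those with $h(w_i)\leq h(u)$. By the preceding paragraph, the coefficients have modulus at most
$$
I_0=\ell_v^{2p}(4\kappa\ell_vp^2\rho)^{c_1\rho}.
$$
Thus $h(w_i)\leq h(u)\leq\rho I_0\,h(w_i)$ for some $i$, which proves the first assertion.

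For the second, Lemma \ref{lem:rank} allows us to suppose that $u=\sum b_j\eta_j$. The same argument, with \eqref{rho} and Lemma \ref{lem:units}, gives $|b_j|\leq N^{O(p\sigma)}$. Then $n\leq4p\,h(u)\leq4pr\Omega\max|b_j|\leq N^{O(p\sigma)}$.
\end{proof}

\subsection{Solutions of comparable height}
A direct packing argument in dimension $\rho$ would give a bound exponential in $p$. We pack products of $p-1$ members of $\cU$ instead. These are distinct, for the same reason as in the construction of Bose and Chowla \cite{BC}.

\begin{lem}\label{lem:packing}
For each $U$, at most $(p\kappa)^{O(\sigma)}$ members of $\cU$ have height in $[U,2U]$.
\end{lem}

\begin{proof}
Suppose that there are $M\geq1$ such members, so that $U\geq N/(8p)$. To a multiset of $p-1$ of them, attach the monic polynomial $f(X)=\prod(X-x_i/z_i)\in\Q[X]$. The product of the multiset is $f(\alpha_1)/f(\alpha_2)$.

If $f$ and $f^*$ give the same product, then $f-cf^*$ vanishes at both $\alpha_1$ and $\alpha_2$, where $c=f(\alpha_1)/f^*(\alpha_1)\in K_1$. The degree of $K_1$ is $1$ or $p$, so the primitive $p$-th roots of unity are conjugate over $K_1$. Hence $f-cf^*$ vanishes at all $p$ roots of $X^p-k$. As its degree is less than $p$, we conclude that $f=f^*$. We thus have
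$$
\binom{M+p-2}{p-1}\geq(M/p)^{p-1}
$$
distinct products, each of height at most $2pU$.

Let $\beta\neq1$ be a quotient of two of these products. By Lemma \ref{lem:close}, we have $|\beta-1|_v\leq8pe^{-U/(4\kappa)}$. Since $h(\beta-1)\leq h(\beta)+\log2$, it follows from \eqref{Liouville} and \eqref{RN} that $h(\beta)\geq U/(8\kappa p^2)$. Comparing the volumes of balls for the height, in a real space of dimension at most $\rho$, we obtain
$$
(M/p)^{p-1}\leq(1+32\kappa p^3)^{\rho}.
$$
As $\rho/(p-1)\ll\sigma$, the lemma follows.
\end{proof}

Lemmas \ref{lem:scales} and \ref{lem:packing} together prove Proposition \ref{prop:count}.

For a given value of $x/z$, the integer $|x^p-kz^p|$ may be a $q$-th power for several primes $q\geq N$. It is then an $n$-th power, where $n$ is their product, so there are at most $c_3p\sigma$ of them. Hence the number of primes that occur as exponents in \eqref{eq-main} is at most
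\begin{equation}\label{primes}
(p\kappa)^{c_5\sigma}\log\ell_v.
\end{equation}

%------------------------------
\section{Proofs of Theorems \ref{thm:main}, \ref{thm:gpf} and \ref{thm:count}}\label{sec:proofs}
%------------------------------

\subsection{Small gaps}
We first prove Theorem \ref{thm:main}. Let $Q\geq p^{C(\varepsilon)}$, with $C(\varepsilon)$ large, and let $0<|k|\leq Q^{1-\varepsilon}$. In Section \ref{sec:large}, take
$$
v=\infty,\qquad\kappa=1,\qquad R=Q^2,\qquad N=Q^{1/3}.
$$
Then \eqref{RN} holds and $\sigma=g+6$. If $x^p-y^q=k$ with $|y|\geq2$ and $q\geq N$, then $x\neq0$, and $(x,|y|,1,q)$ is a solution of \eqref{eq-main}. By \eqref{primes}, this happens for at most $p^{c_5(g+6)}$ primes $q\geq N$. Now
$$
p^{c_5(g-1)}|k|^{-\varepsilon/4}\leq\prod_{\ell^p\mid k}\frac{p^{c_5}}{\ell^{\varepsilon p/4}}\ll_\varepsilon1,
$$
since only finitely many pairs of primes $(p,\ell)$ give a factor exceeding $1$. Summing over $k$, we find that the number of exceptional $q\leq Q$ is at most
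$$
Q^{1/3}+O_\varepsilon\bigl(p^{7c_5}Q^{1-3\varepsilon/4}\bigr).
$$
This is at most $Q^{1-\varepsilon/2}$ if $C(\varepsilon)$ is large enough, proving (i).

For (ii), put $a=1/(C(\varepsilon)+1)$. If $p\leq T^a$, we may apply (i) with $Q=T/p$. These $p$ contribute at most
$$
\sum_{p\leq T^a}(T/p)^{1-\varepsilon/2}\ll_\varepsilon T^{1-\varepsilon/4}
$$
exceptional pairs. By the estimates of Chebyshev and Mertens, the total number of remaining pairs is
\begin{equation}\label{rest}
\ll\frac{T}{\log T}\sum_{T^a<p\leq T^{1/2}}\frac1p\;\ll_a\;\frac{T}{\log T}.
\end{equation}
This completes the proof of Theorem \ref{thm:main}.

\subsection{Gaps with small prime factors}
Let $S$ be a set of $s\geq1$ primes, none exceeding $B$. Suppose that $x\geq1$ and $y\geq2$ are coprime, and that every prime factor of $x^p-y^n$ lies in $S$. Write
$$
x^p-y^n=kz^p,
$$
where $z\geq1$ and $k$ is free of $p$-th powers. There are at most $2p^s$ possibilities for $k$, each with $g=1$, and we have $\gcd(x,z)=1$. Since
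$$
h(x/z)=\sum_{v\in S\cup\{\infty\}}\max\{0,\log|x/z|_v\},
$$
the last condition in \eqref{eq-main} holds with $\kappa=s+1$ at one of these $s+1$ places. The values of $k$ and $x/z$ determine $(x^p,y^n)$.

For Theorem \ref{thm:count}, take $R=pB^s$ and $N=(pB)^C$. As $s<B$, condition \eqref{RN} holds for large $C$, and $\sigma\leq s+1$. By Proposition \ref{prop:count}, the number of pairs is at most
$$
2p^s(s+1)\bigl(p(s+1)\bigr)^{c_3(s+1)}\log B\leq(ps)^{Cs}\log B,
$$
as claimed.

For Theorem \ref{thm:gpf}, let $S$ consist of all the primes up to $B=\frac14\tau\log\tau$. If $\tau$ is large, then $s\leq\tau/3$, so that $p^s\leq Q^{1/3}$. Take $R=4^Bp$ and $N=Q^{1/3}=p^{\tau/3}$. Then $Z\leq(p\tau)^{O(1)}$, so \eqref{RN} holds, and $\sigma\ll\log\tau$. The logarithm of the bound \eqref{primes} is therefore $O((\log\tau)^2\log p)$. The number of primes $q\leq Q$ for which the asserted inequality fails is thus at most
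$$
Q^{1/3}+2(s+1)\,Q^{1/3+O((\log\tau)^2/\tau)}\leq Q^{1/2},
$$
provided that $\tau$ exceeds an absolute constant.

Finally, let $B$ be fixed. Choose $\tau_0\geq C$ with $\frac14\tau_0\log\tau_0\geq B$, and put $a=1/(\tau_0+1)$. The primes $p\leq T^a$ contribute at most $\sum_p(T/p)^{1/2}\ll T^{3/4}$ pairs admitting $P(x^p-y^q)\leq B$, and the other pairs are counted by \eqref{rest}. This completes the proof of Theorem \ref{thm:gpf}.

%------------------------------
\section{Concluding remarks}
%------------------------------

Two obstacles separate Theorem \ref{thm:main} from Pillai's conjecture. The first is that inequality \eqref{product} improves on a bound exponential in $p$ only when many solutions belong to the same field. We therefore bound the number of exceptional exponents without being able to locate them, and we cannot exclude a single solution for each $p$.

The second is that there must be enough exponents available to outweigh the class number and regulator of $\Q(k^{1/p})$. Our bound for these is of size $\exp(cp\log p)$, while the product of all the primes up to $2p$ is only $\exp(O(p))$. Even with much better constants in Theorem \ref{thm:index}, we would not expect the method to reach the range $p<q<2p$. As it stands, it misses the pairs with $q<p^{C(\varepsilon)}$, which is why the exceptional proportion in Theorem \ref{thm:main}(ii) is bounded only by $O_\varepsilon(1/\log\log T)$.

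\end{document}
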